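\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\title[Jacobi statistics at the Thouless time]
{Random phases, Jacobi statistics and microscopic freeness at the Thouless time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
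\newcommand{\bff}{\mathbf{f}}

\begin{document}

\begin{abstract}
We study products of arbitrary $n\times n$ unitary matrices separated by
independent random diagonal phases. The squared moduli of the entries of the
factors define a Markov chain. Once the number of factors exceeds its relaxation
time by a power of $\log n$, the product can replace a Haar unitary matrix in any
polynomial matrix model, down to the scale of single eigenvalues. In particular,
a product of two projections then has sine, Airy and Bessel statistics. This
applies, at the diffusive time, to Schr\"odinger evolutions with noise, to random
circuits and to the quantum exclusion process.
\end{abstract}

\maketitle

\section{Introduction.}

Let $\pi,\tilde\pi$ be orthogonal projections of $\C^n$. Collins \cite{Co}
proved that if $U$ is Haar distributed, then $\pi U\tilde\pi U^*\pi$ is a Jacobi
ensemble, and he deduced that its local statistics are universal. He asked what
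happens for other models of free probability. Universality has since been
obtained for compressions \cite{Me}, for sums \cite{CL}, and for polynomials in
Wigner matrices \cite{GHW}. These results generalize the polynomial, but the
matrices are still put in general position by order $n^2$ random variables with
no spatial structure.

Here we ask which rotations produce universality, and how fast. We take
\begin{equation}\label{model}
U_T=D_TV_TD_{T-1}\cdots D_1V_1D_0 ,
\end{equation}
where the $V_t$ are unitary matrices, constant or random, the $D_t$ are uniform
diagonal unitary matrices, and all factors are independent. The doubly stochastic
matrix $K_t=(|V_t(a,i)|^2)_{a,i}$ is the classical dynamics underlying $V_t$.
Our only hypothesis is that it relaxes.

\begin{assumption}\label{gap}
There is $\tau\ge1$ such that $\E\|K_tg\|^2\le(1-\tau^{-1})\|g\|^2$ for all $t$
and all $g\in\C^n$ with $\sum_ig_i=0$.
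\end{assumption}

No locality, flatness or invariance of $V_t$ is required. For a particle hopping
on a torus of side $R$, in any fixed dimension, $\tau$ has order $R^2$. In
physics $\tau$ is called the Thouless time, and random matrix behavior is
expected beyond it; see \cite{Ta} for a conjecture in this spirit. Everything
below rests on Theorem \ref{main}, in which $\mu_n$ is the Haar measure of the
unitary group $\mathbb U_n$.

\begin{theorem*}
There are absolute constants $C_0,n_0$ with the following property. Let
$n\ge n_0$, $\log n\le L\le n^{1/100}$ and $T\ge\tau L^{C_0}$. Under Assumption
\ref{gap}, every polynomial $\Phi$ of degree at most $nL$ in the entries of $U$
and $\bar U$ satisfies
$$\Big|\E\Phi(U_T)-\int\Phi\,d\mu_n\Big|\le3e^{-L}\sup_{\mathbb U_n}|\Phi| .$$
\end{theorem*}

Asymptotic freeness is a statement about polynomials of bounded degree, whereas
resolving single eigenvalues takes degree $n$. The theorem reaches that degree at
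a logarithmic cost. Its consequences are Theorems \ref{transfer} and
\ref{jacobi} and Proposition \ref{lower}:

\begin{theorem*}
Suppose that Assumption \ref{gap} holds and that $T\ge\tau(\log n)^{4C_0}$.
\begin{itemize}
\item For any selfadjoint polynomial in independent copies of $U_T$, their
adjoints and bounded constant matrices, the eigenvalue correlations agree with
those of the Haar model at resolution $1/(n\log n)$, everywhere in the spectrum.
\item For arbitrary constant projections with ranks proportional to $n$, the
matrix $\pi U_T\tilde\pi U_T^*\pi$ has sine statistics in the bulk, Airy
statistics at a soft edge and Bessel statistics at a hard edge. The eigenvalues
of $U_T$ have sine statistics.
\end{itemize}
Conversely, if $V_t=V$ is constant and its classical matrix is symmetric, then
$U_T$ is distinguished from a Haar matrix by a quadratic polynomial as long as
$T=O(\tau)$, where $\tau\geq 2$ is the best constant in Assumption \ref{gap}.
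\end{theorem*}

Let us compare this with earlier work. Anderson and Farrell \cite{AF} showed that
signed permutations and Hadamard matrices suffice for asymptotic freeness, which
is a global statement. Among products of sparse rotations, the best understood is
Kac's walk, which corresponds to the complete graph. It needs about $n^2$ steps
to mix in total variation \cite{PS,Li}. Shorter walks give Johnson--Lindenstrauss
embeddings \cite{JPSSS}, and Pillai, Smith and Vaikuntanathan \cite{PSV} study
them against polynomial tests of low degree. The usual way to treat degree $k$ is
to iterate a spectral gap, as in \cite{BHH}. This costs a factor $k\log n$, so
for local statistics it would give $T\approx\tau n$ at best.

To remove the factor $n$, we prove a gap that grows with the degree. After time
$\tau$, up to logarithms, the product \eqref{model} is delocalized. We then show
that for fixed delocalized matrices, three averages over phases contract a
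representation of degree $m$ by a factor exponentially small in $m$ (Theorem
\ref{three}). The reason is an uncertainty principle: a tensor in a non-trivial
representation cannot have almost zero weight in two bases that are delocalized
with respect to each other.

Part \ref{sec-deloc} establishes delocalization. Part \ref{sec-three} contains the
uncertainty principle and the proof of the main theorem. Part \ref{sec-local}
derives the local statistics, and Part \ref{sec-end} discusses examples and
optimality. Throughout, $n$ is larger than an absolute constant, and $C$ denotes
absolute constants.

\section{Classical relaxation and delocalization.}\label{sec-deloc}

\subsection{A reminder of representation theory.}

Let $(\rho_\lambda,\cV_\lambda)$ be the irreducible representation of
$\mathbb U_n$ with highest weight $\lambda_1\ge\dots\ge\lambda_n$, and put
$|\lambda|=\sum|\lambda_i|$. A polynomial of degree $k$ in $U,\bar U$ is a sum of
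coefficients of representations with $|\lambda|\le k$. The Fourier coefficients
of $\Phi$ have norm at most $\int|\Phi|d\mu_n$. Hence, for any probability
measure $\nu$,
\begin{equation}\label{fourier}
\Big|\int\Phi\,d\nu-\int\Phi\,d\mu_n\Big|\le\int|\Phi|\,d\mu_n
\sum_{\lambda\ne0}(\dim\cV_\lambda)^2\Big\|\int\rho_\lambda\,d\nu\Big\| ,
\end{equation}
where the sum is over the $\lambda$ that occur in $\Phi$.

Let $\rho$ be a unitary representation. For a unit vector $u$, put
$Q(u)=d\rho(uu^*)$. An orthonormal basis $\bff=(f_a)$ defines a maximal torus. We
write $P_\bff$ for the projection on its invariant vectors, which form the common
kernel of the $Q(f_a)$. We write $\cA_\bff X$ for the average of
$\rho(D)X\rho(D)^*$ over this torus. For the canonical basis $\be=(e_i)$, put
$$Q_i=Q(e_i),\qquad E_{ij}=d\rho(e_ie_j^*),\qquad
C_{ij}=E_{ij}E_{ji}+E_{ji}E_{ij}\ge0 .$$

On $\cV_\lambda$, the Casimir operator $\sum_{i<j}C_{ij}+\sum Q_i^2$ equals
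$\sum\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)$. Moreover
$\sum Q_i^2\le\sum\lambda_i^2$. If $\sum\lambda_i=0$, then
$\sum_j|\lambda_i-\lambda_j|\ge n|\lambda_i|$, and therefore
\begin{equation}\label{casimir}
\sum_{i<j}C_{ij}\ge\frac{n|\lambda|}2\qquad\text{on }\cV_\lambda .
\end{equation}

For $W\in\mathbb U_n$, let $b_{ij}(W)=\sum_a|W_{ai}|^2|W_{aj}|^2$. Take
$f_a=W^*e_a$ and expand $Q(f_a)$ in the $E_{ij}$. Averaging its square keeps only
the terms $E_{ij}E_{ji}$ and $E_{ii}E_{jj}$, and the latter form a square. Thus
\begin{equation}\label{mean}
\cA_\be\sum_aQ(f_a)^2\ge\sum_{i<j}b_{ij}(W)\,C_{ij}.
\end{equation}
On $\cV_\lambda$ we also have $\sum_aQ(f_a)^2\le|\lambda|^2(1-P_\bff)$. So every
unit vector $v=P_\be v$ of $\cV_\lambda$ satisfies
\begin{equation}\label{onestep}
\|P_\be\rho_\lambda(W)v\|^2=\|P_\bff v\|^2
\le1-|\lambda|^{-2}\sum_{i<j}b_{ij}(W)\langle v,C_{ij}v\rangle .
\end{equation}

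Finally, $b(V_t)=K_t^*K_t$. With $w_{ij}=\E\,b_{ij}(V_t)$, Assumption \ref{gap}
is therefore equivalent to the Poincar\'e inequality
\begin{equation}\label{poincare}
\sum_{i<j}w_{ij}|g_i-g_j|^2\ge\tau^{-1}\min_{c\in\C}\sum_i|g_i-c|^2 .
\end{equation}

\subsection{The image of one vector.}

Let $\log n\le L\le n^{1/100}$. A \emph{segment} of length $T'$ is a product
$D_{t+T'}V_{t+T'}\cdots V_{t+1}D_t$.

\begin{lemma}\label{column}
Let $W$ be a segment of length at least $\tau L^5$ and let $u$ be a unit vector.
Let $G$ be a polynomial of degree $p\le30L$ in $|x_1|^2,\dots,|x_n|^2$ which is
nonnegative on the unit sphere. Then $\E G(Wu)\le2\int G(Uu)\,d\mu_n(U)$.
\end{lemma}

\begin{proof}
The function $G(Uu)$ is a coefficient of $\End(\Sym^p\C^n)$, which is the sum of
the $\cV_\lambda$ with $\lambda=(k,0,\dots,0,-k)$, $0\le k\le p$. Fix $k\ge1$ and
let $a_i$ be the bosonic annihilation operators. Then $\cV_\lambda$ is the kernel
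of $F\mapsto\sum_ia_iFa_i^*$ in $\End(\Sym^k\C^n)$, and $E_{ij}F=[a_i^*a_j,F]$.

A vector of weight zero is a diagonal operator, that is, a function $F$ of the
occupation numbers. For occupation numbers $\eta$ with sum $k-1$, put
$g^\eta_i=F(\eta+e_i)$. Then
\begin{gather*}
\sum_i(\eta_i+1)g_i^\eta=0,\qquad
\sum_{\eta,i}(\eta_i+1)|g^\eta_i|^2=k\|F\|^2,\\
\|E_{ij}F\|^2=\sum_\eta(\eta_i+1)(\eta_j+1)|g_i^\eta-g_j^\eta|^2 .
\end{gather*}
We now argue as Kim and Sau do for the inclusion process \cite{KS}. Since
$1\le\eta_i+1\le k$, inequality \eqref{poincare} gives
$$\sum_{i<j}w_{ij}\|E_{ij}F\|^2\ge\frac1{\tau k}\sum_\eta\min_c
\sum_i(\eta_i+1)|g_i^\eta-c|^2=\frac{\|F\|^2}\tau .$$
By \eqref{onestep} and Jensen's inequality,
$\|P_\be\,\E\rho_\lambda(V_t)P_\be\|^2\le1-1/(2\tau p^2)$. The sum in
\eqref{fourier} is thus at most $n^{4p}\exp(-L^5/4p^2)\le1$.
\end{proof}

\subsection{Submatrices.}

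We call $W\in\mathbb U_n$ \emph{$\Lambda$-spread} if it has the two following
properties.
\begin{itemize}
\item[(S1)] For every $s$, each submatrix with at most $s$ rows and at most $s$
columns has squared operator norm at most $\Lambda s/n$.
\item[(S2)] $b_{ij}(W)\ge1/(2n)$ for all $i\ne j$.
\end{itemize}

We use an inequality of Rudelson and Vershynin \cite[Lemma 3.5]{RV}, in
homogeneous form. Let $x_1,\dots,x_k\in\C^N$, $k\le N$, have coordinates bounded
by $\kappa$. Let $\varepsilon_l$ be independent uniform signs, and let $x^S$ be
the restriction of $x$ to $S$. Then, for $2\le r\le N$,
\begin{equation}\label{rv}
\E\max_{|S|\le r}\Big\|\sum_l\varepsilon_lx_l^S(x_l^S)^*\Big\|
\le C\kappa\sqrt r\,(\log N)^2\max_{|S|\le r}\Big\|\sum_lx_l^S(x_l^S)^*\Big\|^{1/2}.
\end{equation}
The idea of combining the mixing of one vector with such a chaining bound comes
from \cite{JPSSS}.

\begin{proposition}\label{spread}
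A segment of length $2\lceil\tau L^5\rceil$ is $L^7$-spread with probability at
least $1-e^{-3L}$.
\end{proposition}

\begin{proof}
Let $k=\lceil6L\rceil$, and let $x$ be uniform on the unit sphere. In
distribution, the segment is $W=W_1\,\mathrm{diag}(\varepsilon_l)\,W_2$, where
$W_1,W_2$ are segments of half the length and the three factors are independent.
We have $\E|x_a|^{2k}\le(k/n)^k$. By Lemma \ref{column}, outside an event of
probability $4n^2e^{-k}$, all entries of $W_1$ and $W_2$ have squared modulus at
most $ek/n$.

Condition on such $W_1,W_2$ and put $x_l=(W_1e_l,W_2^*e_l)\in\C^{2n}$. Then
$\|\sum x_lx_l^*\|=2$, and $W$ is an off-diagonal block of
$\sum\varepsilon_lx_lx_l^*$. Apply \eqref{rv} with $r=2s$. By the
Kahane--Khintchine inequality, the $L^k$ norm of the maximum is at most
$C\sqrt k$ times its mean. So, outside an event of probability $e^{-k}$, all
$s\times s$ submatrices of $W$ have squared norm at most
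$Ck^2(\log n)^4s/n\le L^7s/n$. A union bound over $s$ gives (S1).

Next, let $Z(x)=n\|x\|_4^4-2$. We can write $|x_a|^2=y_a/\sum_by_b$ with
independent exponential variables $y_a$. Truncating them at $n^{1/10}$ and using
Hoeffding's inequality, we get $\mathbb P(|Z|>1/10)\le\exp(-n^{1/20})$. Since
$|Z|\le n$, it follows that $\E Z^{2k}\le2\cdot100^{-k}$. By Lemma \ref{column},
for each unit vector $u$ we have $|Z(Wu)|\le1/3$ outside an event of probability
$4e^{-k}$. Apply this to the vectors $e_i$ and $(e_i+\omega e_j)/\sqrt2$ with
$\omega^4=1$. The identity
$$\frac14\sum_{\omega^4=1}\|W(e_i+\omega e_j)\|_4^4
=\|We_i\|_4^4+\|We_j\|_4^4+4b_{ij}(W)$$
then gives $4nb_{ij}(W)\ge4\cdot\frac53-2\cdot\frac73=2$. The total probability
excluded is at most $Cn^2e^{-k}\le e^{-3L}$.
\end{proof}

\section{Product of three torus projections.}\label{sec-three}

The next statement is deterministic.

\begin{theorem}\label{three}
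Let $\Lambda\ge(\log n)^7$ and let $W,W'$ be $\Lambda$-spread. If
$0<|\lambda|\le\Lambda n$, then
$$\|P_\be\,\rho_\lambda(W')\,P_\be\,\rho_\lambda(W)\,P_\be\|
\le\exp(-\Lambda^{-300}|\lambda|).$$
\end{theorem}

Define the bases $\bd=(We_i)$ and $\bff=(W'^*e_a)$. The norm to be estimated is
that of $P_\bff P_\be P_\bd$ on $\cV_\lambda$. We may assume $\sum\lambda_i=0$,
since otherwise $P_\be=0$. Put $m=|\lambda|$. By \eqref{casimir},
\eqref{onestep} and (S2), we have $\|P_\bff P_\be\|^2\le1-1/(4m)$. This proves
the theorem when $m<\Lambda^{145}$. For the rest of the proof we assume
$$\Lambda^{145}\le m\le\Lambda n,\qquad\text{and we put}\qquad M=\Lambda^5 .$$
In particular $n\ge\Lambda^{144}$. Note also that (S1) gives
$|\langle e_i,f_a\rangle|^2\le\Lambda/n$.

\subsection{Particles.}

We embed $\cV_\lambda$ in
$\cH=(\C^n)^{\otimes m/2}\otimes(\overline{\C^n})^{\otimes m/2}$, and denote the
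representation on $\cH$ by $\rho$. The $m$ factors are called \emph{particles}.
Those of the first kind have charge $+1$ and the others have charge $-1$. For a
matrix $X$, let $X_p$ act on particle $p$ as $X$ or as $\bar X$, according to its
charge. For unitary $g$,
\begin{equation}\label{expand}
\rho(g)=\prod_pg_p=\sum_{J\subset\{1,\dots,m\}}\ \prod_{p\in J}(g_p-1).
\end{equation}

For a unit vector $u$, let $N^\pm(u)$ be the sum of the projections $(uu^*)_p$
over the particles of charge $\pm1$, and let $N(u)=N^+(u)+N^-(u)$. Then
$Q(u)=N^+(u)-N^-(u)$. We abbreviate
$$e_{ip}=(e_ie_i^*)_p,\qquad f_{ap}=(f_af_a^*)_p,\qquad N_i^\pm=N^\pm(e_i),
\qquad N_i=N(e_i).$$
In the product basis built from $\be$, each particle occupies a \emph{site} $i$.
In the one built from $\bff$, each particle occupies a \emph{mode} $a$. We shall
compare the two operators
$$\cB=\sum_iN_i\,1[Q_i\ne0\text{ or }N_i>M],\qquad
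O=\sum_a1[Q(f_a)\ne0,\ N(f_a)\le M].$$
Both lie between $0$ and $m$. Moving one particle to another site changes $\cB$
by at most $2(M+1)\le4M$.

We also need the bound
\begin{equation}\label{cij}
C_{ij}\le4N_iN_j+2N_i+2N_j .
\end{equation}
To see it, write $E_{ij}=E^+-E^-$, where $E^+$ moves a positive particle from $j$
to $i$ and $E^-$ moves a negative particle from $i$ to $j$. The matrix
$(E^+)^*E^+$ has nonnegative entries, preserves the occupation numbers, and has
row sums $N_j^+(N_i^++1)$. Hence it is bounded by $N_j^+(N_i^++1)$. Likewise
$(E^-)^*E^-\le N_i^-(N_j^-+1)$. Now use
$E_{ij}^*E_{ij}\le2(E^+)^*E^++2(E^-)^*E^-$ and add the same bound for $E_{ji}$.

\subsection{Random phases prevent crowding.}

\begin{lemma}\label{crowd}
Let $\mathbf g,\mathbf h$ be orthonormal bases whose transition matrix satisfies
{\rm(S1)}. For a set $S$ of $s\ge1$ indices, let $N_S=\sum_{a\in S}N(h_a)$. Then
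$$\big\|\cA_{\mathbf g}\,1[N_S>Ms]\big\|\le e^{-\Lambda s}.$$
\end{lemma}

\begin{proof}
We use coordinates in the basis $\mathbf g$. Let $F$ be the $n\times s$ matrix
with columns $h_a$, $a\in S$. Let $q=\lceil n/s\rceil$, so that $n\le qs\le2n$.
Take independent uniform diagonal unitaries $D^1,\dots,D^q$, and put $Z_k=D^kF$
and $Z=(Z_1,\dots,Z_q)$.

We first bound $\|Z\|$, splitting off large coordinates as in \cite{KW}. Fix unit
vectors $x\in\C^n$ and $y=(y_1,\dots,y_q)\in(\C^s)^q$. By (S1), the $s$ largest
coordinates of $Fy_k$ have total squared modulus at most $\Lambda s\|y_k\|^2/n$.
They contribute at most $\sqrt{\Lambda sq/n}\le\sqrt{2\Lambda}$ to
$|\langle x,Zy\rangle|$. Each other coordinate has squared modulus at most
$\Lambda\|y_k\|^2/n$. So the remainder of $\langle x,Zy\rangle$ is a combination
of independent phases whose squared coefficients sum to at most $\Lambda/n$. By
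Hoeffding's inequality its modulus exceeds $5\Lambda$ with probability at most
$4e^{-6\Lambda n}$. The two spheres have $\frac14$-nets with at most $9^{6n}$
pairs of points. Thus $\|Z\|\le12\Lambda$ outside an event of probability
$e^{-4\Lambda n}$.

Suppose that $\|Z\|\le12\Lambda$. Let $G$ be the strictly lower block triangular
part of $Z^*Z$. A dyadic decomposition writes $G$ as a sum of
$\lceil\log_2q\rceil$ direct sums of submatrices of $Z^*Z$. Hence
$\|G\|\le C\Lambda^2\log n$. For complex $\zeta_k$, let $c$ be the block diagonal
matrix with scalar blocks $e^{-\zeta_k}-1$. The $Z_kZ_k^*$ are projections, so
$$e^{-\zeta_qZ_qZ_q^*}\cdots e^{-\zeta_1Z_1Z_1^*}=1+Zc(1-Gc)^{-1}Z^* .$$
This has norm at most $2$ when all $|\zeta_k|\le2\Lambda^{-3}$. Put
$N_{(k)}=\rho(D^k)N_S\rho(D^k)^*$. The ordered product
$\prod_ke^{-\zeta_kN_{(k)}}$ is a tensor product of $m$ such matrices or their
conjugates. It therefore has norm at most $2^m$ on the same polydisc.

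Let $r=\lceil8\Lambda s\rceil+1$, $t=\Lambda^{-3}/r$, and
$$\varphi(N)=(1-e^{-tN})^r=\int_{[0,t]^r}N^re^{-(t_1+\dots+t_r)N}\,dt_1\cdots dt_r.$$
Apply Cauchy's estimate with radius $\Lambda^{-3}$ to the $r$-th derivative in
each $\zeta_k$. This gives
$$\Big\|\prod_k\varphi(N_{(k)})\Big\|\le2^m(r!/r^r)^q\le2^{m-(r-1)q}
\le e^{-4\Lambda n}.$$
When $\|Z\|>12\Lambda$, this product still has norm at most $1$. By independence,
its expectation is the $q$-th power of the selfadjoint operator
$\cA_{\mathbf g}\varphi(N_S)$. Hence
$\|\cA_{\mathbf g}\varphi(N_S)\|\le(2e^{-4\Lambda n})^{1/q}\le2e^{-2\Lambda s}$.
Finally, $N>Ms$ implies $tN\ge\Lambda/10$, and then
$\varphi(N)\ge1-re^{-\Lambda/10}\ge1/2$.
\end{proof}

\subsection{Commutator estimates.}

\begin{lemma}\label{commute}
Let $u,u'$ be unit vectors with $\delta=|\langle u,u'\rangle|\le1/100$. Let $A$
be a real function of $N^\pm(u)$, and $A'$ a real function of $N^\pm(u')$. Assume
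that both are bounded by $1$ and vanish when the corresponding total number
exceeds $2M$. Then, for any number of particles,
$$\big\|(N(u)+1)^{1/2}[A,A']\big\|\le CM^{3/2}\delta .$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the plane spanned by $u$ and $u'$. Write $u'=gu''$, where $u''\in\Pi$
is orthogonal to $u$, and $g$ is unitary, trivial on $\Pi^\perp$, with
$\|g-1\|\le2\delta$. Then $A'=\rho(g)A''\rho(g)^*$, where $A''$ is a function of
$N^\pm(u'')$ and commutes with $A$.

All these operators preserve the subspace where a given set of $r$ particles lies
in $\Pi$ and the others lie in $\Pi^\perp$. On that subspace $N(u)+N(u'')=r$ and
$\|\rho(g)-1\|\le2r\delta$, so $\|[A,A']\|\le8r\delta$. This suffices if
$r\le8M$. If $r>8M$, only the terms of \eqref{expand} with $|J|\ge r-4M\ge r/2$
contribute to $A\rho(g)A''$. Therefore $\|A'A\|=\|AA'\|\le(8\delta)^{r/2}$, and
$2\sqrt{r+1}\,(8\delta)^{r/2}\le C\delta$.
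\end{proof}

For $j=(j^+,j^-)$ with $j^++j^-\le2M$, let $A_{i,j}$ be the projection on
$(N_i^+,N_i^-)=j$. The next lemma bounds the gradient of $O$ in the directions of
the sites. Measuring an observable by its one-particle differences is an idea
from \cite{DMTL}.

\begin{lemma}\label{gradient}
Let $X_i=N_i$ for all $i$, or $X_i=Q_i$ for all $i$. For every such $j$ and every
unit vector $\psi\in\cH$,
$$\sum_i\big\|[X_i,O]A_{i,j}\psi\big\|^2\le CM^3\Lambda^2m .$$
\end{lemma}

\begin{proof}
A superscript $(p)$ means that particle $p$ is left out of the occupation
numbers. Put
$$\Delta_p=O-O^{(p)}=\sum_af_{ap}\gamma_{ap},\qquad
\Delta_{pq}=\Delta_p-\Delta_p^{(q)}\quad(p\ne q).$$
Here $\gamma_{ap}$ is a function of the occupation of mode $a$ by the particles
other than $p$. It is bounded by $1$ and vanishes when they are more than $M$.
All these operators are diagonal in the basis of modes, and $\|\Delta_p\|\le1$.
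The operator $\Delta_{pq}$ vanishes unless $p$ and $q$ share a mode with at most
$M$ other particles. Hence
\begin{equation}\label{second}
\sum_{q\ne p}\Delta_{pq}^2\le4(M+1).
\end{equation}
We have $X_i=\sum_pc_pe_{ip}$ with $c_p=\pm1$, and $O^{(p)}$ commutes with
$e_{ip}$. So $[X_i,O]=Y_i-Y_i^*$, where $Y_i=\sum_pc_pe_{ip}\Delta_p$. Write
$$\psi_i=A_{i,j}\psi,\qquad
\Sigma=\sum_{i,p}\|N_i^{1/2}e_{ip}\Delta_p\psi_i\|^2 .$$

\emph{Step 1: $\Sigma\le CM^3\Lambda^2m$.}
Fix $i$ and $p$. We can write $\psi_i=A'\psi+A''e_{ip}\psi$, where $A'$ and $A''$
are functions of the occupation of site $i$ by the particles other than $p$. They
are bounded by $1$ and vanish above $2M$. For such a function $A$ and any vector
$\chi$,
$$e_{ip}\Delta_pA\chi=Ae_{ip}\Delta_p\chi+\sum_ae_{ip}f_{ap}[\gamma_{ap},A]\chi .$$
We have $N_i=N_i^{(p)}+1$ on the range of $e_{ip}$. Moreover
$\|e_{ip}f_{ap}\|\le\sqrt{\Lambda/n}$ and $\sum_a\|f_{ap}\chi\|\le\sqrt n\|\chi\|$.
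Lemma \ref{commute}, applied to the particles other than $p$, gives
$$\|N_i^{1/2}e_{ip}\Delta_pA\chi\|\le\sqrt{2M+1}\,\|e_{ip}\Delta_p\chi\|
+CM^{3/2}\Lambda n^{-1/2}\|\chi\| .$$
Use this with $\chi=\psi$ and with $\chi=e_{ip}\psi$. In both cases
$\sum_i\|e_{ip}\Delta_p\chi\|^2\le1$. Squaring and summing over $i$ and $p$ proves
the claim.

\emph{Step 2: the terms $Y_i$.}
The Cauchy--Schwarz inequality, applied to each coordinate in the basis of sites,
gives $\sum_i\|Y_i\psi_i\|^2\le\Sigma$.

\emph{Step 3: the terms $Y_i^*$.}
We have
$$\sum_i\|Y_i^*\psi_i\|^2\le\sum_{i,p,q}
|\langle\psi_i,e_{ip}\Delta_p\Delta_qe_{iq}\psi_i\rangle| .$$
Since $\|e_{ip}\psi_i\|\le\|e_{ip}\psi\|$, the terms $p=q$ contribute at most
$m$. For $p\ne q$,
$$\Delta_p\Delta_q=\Delta_q^{(p)}\Delta_p^{(q)}+\sum_af_{ap}f_{aq}G_a ,$$
where $G_a$ acts on the remaining particles and $\|G_a\|\le2$. The sum over $a$
contributes at most
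$$\frac{2\Lambda}n\sum_a\|e_{ip}f_{aq}\psi_i\|\,\|f_{ap}e_{iq}\psi_i\|
\le\frac{2\Lambda}n\|e_{ip}\psi\|\,\|e_{iq}\psi\| .$$
Summed over $i,p,q$, this is at most $2\Lambda m^2/n\le2\Lambda^2m$.

For the main term, observe that $\Delta_q^{(p)}$ does not act on $p$ and
$\Delta_p^{(q)}$ does not act on $q$. Hence
$$e_{ip}\Delta_q^{(p)}\Delta_p^{(q)}e_{iq}=\Delta_q^{(p)}e_{ip}e_{iq}\Delta_p^{(q)} .$$
By the Cauchy--Schwarz inequality, its total contribution is at most
$$\sum_{i,\,p\ne q}\|e_{ip}e_{iq}\Delta_p^{(q)}\psi_i\|^2
\le2\Sigma+2\sum_{i,\,p\ne q}\|e_{ip}e_{iq}\Delta_{pq}\psi_i\|^2 .$$
The range of $\Delta_{pq}$ lies in that of the projection $\sum_af_{ap}f_{aq}$,
and
$$\Big\|e_{ip}e_{iq}\sum_af_{ap}f_{aq}\Big\|^2
=\sum_a|\langle e_i,f_a\rangle|^4\le\frac\Lambda n .$$
By \eqref{second}, the last sum over $i,p,q$ is at most $4\Lambda(M+1)m$.
\end{proof}

\subsection{An uncertainty principle.}

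For a unit vector $\psi$, we write $\langle X\rangle=\langle\psi,X\psi\rangle$.

\begin{proposition}\label{uncertain}
If a unit vector $\psi\in\cV_\lambda$ satisfies
$\langle\cB\rangle\le\Lambda^{-60}m$, then $\langle O\rangle\ge\Lambda^{-11}m$.
\end{proposition}

\begin{proof}
Give site $i$ the label $\xi_i=Q_i$ if $N_i\le2M$, and $\xi_i=\infty$ otherwise.
Put
$$\cM_iX=\sum_x1[\xi_i=x]\,X\,1[\xi_i=x],\qquad\cM=\prod_i\cM_i .$$
We replace $O$ successively by $\cM O$ and by $\cM\cA_\be O$. The last operator
is then compared with the Casimir operator.

\emph{Step 1.}
In this step $\psi$ is any unit vector of $\cH$. Order the labels with $0$ first
and $\infty$ last. Let $R_{i,j}$ be the projection on the labels $\xi_i$ that come
strictly after $j^+-j^-$. Then
$$\langle O-\cM_iO\rangle=2\,\mathrm{Re}\sum_{j^++j^-\le2M}
\langle R_{i,j}\psi,OA_{i,j}\psi\rangle .$$
Split $R_{i,j}=R'+R''$, where $R''=1[\xi_i=\infty]$. We have
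\begin{align*}
R'OA_{i,j}&=(Q_i-j^++j^-)^{-1}R'\,[Q_i,O]A_{i,j},\\
R''OA_{i,j}&=(N_i-j^+-j^-)^{-1}R''\,[N_i,O]A_{i,j}.
\end{align*}
The two inverses are bounded by $1$ on the ranges of $R'$ and $R''$. Moreover
$\sum_iR_{i,j}\le\sum_i1[\xi_i\ne0]\le\cB$, and there are at most $CM^2$ values
of $j$. By Lemma \ref{gradient} and the Cauchy--Schwarz inequality,
\begin{equation}\label{generator}
\Big|\sum_i\langle O-\cM_iO\rangle\Big|\le CM^{7/2}\Lambda\sqrt{m\langle\cB\rangle}.
\end{equation}
The semigroup $\mathcal P_t=\prod_i(e^{-t}+(1-e^{-t})\cM_i)$ has generator
$\sum_i(\cM_i-1)$. It is an average of conjugations by unitaries that are
diagonal in the basis of sites. These commute with $\cB$, so the right hand side
of \eqref{generator} bounds $|\frac d{dt}\langle\mathcal P_tO\rangle|$. Also
$\|\mathcal P_tO-\cM O\|\le mne^{-t}$. Taking $t=2\log n$, we obtain
\begin{equation}\label{stepone}
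|\langle O\rangle-\langle\cM O\rangle|
\le CM^{7/2}\Lambda(\log n)\sqrt{m\langle\cB\rangle}+m/n .
\end{equation}

\emph{Step 2.}
Decompose $\psi=\sum_\xi\psi_\xi$ according to the values of all the labels. Then
$\langle\cM X\rangle=\sum_\xi\langle\psi_\xi,X\psi_\xi\rangle$. Fix $\xi$ and let
$S=\{i:\xi_i=\infty\}$. The charges outside $S$ are fixed. So a diagonal unitary
acts on $\psi_\xi$, up to a scalar, as $\rho(e^{iH})$, where $H$ is real,
diagonal, supported on $S$, and $\|H\|\le\pi$. Along the path
$\rho(e^{itH})\psi_\xi$, the derivative of the expectation of $O$ is the
expectation of $\sum_p\pm i[\Delta_p,H_p]$. Its modulus is at most
$$2\pi\|\psi_\xi\|\sum_p\Big\|\sum_{i\in S}e_{ip}\psi_\xi\Big\|
\le2\pi\sqrt m\,\|\psi_\xi\|\,\|\cB^{1/2}\psi_\xi\| .$$
Integrate in $t$, average over the torus and sum over $\xi$. This gives
\begin{equation}\label{steptwo}
|\langle\cM O\rangle-\langle\cM\cA_\be O\rangle|\le2\pi\sqrt{m\langle\cB\rangle}.
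\end{equation}

\emph{Step 3.}
In the basis of modes one sees that
$$M^2O\ge\sum_aQ(f_a)^2-m^2\sum_a1[N(f_a)>M].$$
By \eqref{mean}, (S2) and Lemma \ref{crowd} with $s=1$,
$$M^2\cA_\be O\ge\frac1{2n}\sum_{i<j}C_{ij}-m^2ne^{-\Lambda}.$$
The operator $C_{ij}$ commutes with $N_i+N_j$, and $C_{ij}1[N_i+N_j\le2M]$
commutes with all the labels. Hence $\cM C_{ij}\ge C_{ij}1[N_i+N_j\le2M]$. If
$N_i+N_j>2M$, one of the two numbers exceeds $M$. So \eqref{cij} gives
$$\sum_{i<j}C_{ij}1[N_i+N_j>2M]\le(6m+2n)\cB\le8\Lambda n\,\cB .$$
Since $\psi\in\cV_\lambda$, inequality \eqref{casimir} now yields
$$M^2\langle\cM\cA_\be O\rangle\ge\frac m4-4\Lambda\langle\cB\rangle
-m^2ne^{-\Lambda}\ge\frac m5 .$$
The errors in \eqref{stepone} and \eqref{steptwo} add up to at most
$\Lambda^{19}\sqrt{m\langle\cB\rangle}+m/n\le2\Lambda^{-11}m$. Therefore
$\langle O\rangle\ge(\frac15\Lambda^{-10}-2\Lambda^{-11})m\ge\Lambda^{-11}m$.
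\end{proof}

\subsection{The exponential bound.}

\begin{proof}[End of the proof of Theorem \ref{three}]
Put
$$\ell=\Lambda^{-144}m\ge\Lambda,\qquad s=\lfloor\Lambda^{-66}m\rfloor,\qquad
\theta=\frac s{6m}.$$
Let $v_0\in\cV_\lambda$ be a unit vector and let $v=P_\be P_\bd v_0$. We suppose
that $\|P_\bff v\|>e^{-\ell}$ and derive a contradiction.

Let $\cB_0=\sum_iN_i1[N_i>M]$. If $\cB_0>Ms$, then the $s$ most occupied sites
contain more than $Ms$ particles. The vector $P_\bd v_0$ is invariant under the
torus of $\bd$. So Lemma \ref{crowd} and a union bound give
$$\|1[\cB_0>Ms]P_\bd v_0\|^2\le n^se^{-\Lambda s}\le4^{-s}.$$
The projection $P_\be$ commutes with $\cB_0$, and $\cB=\cB_0$ on its range. Hence
$\|1[\cB>Ms]v\|\le2^{-s}$.

Now consider
$$\chi=\prod_a\cos(\theta Q(f_a))\,v .$$
This is the average of $\rho(g)v$ over the matrices
$g=\sum_ae^{\pm i\theta}f_af_a^*$, so $\chi\in\cV_\lambda$. Since
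$P_\bff\chi=P_\bff v$, we have $\|\chi\|>e^{-\ell}$. Let $\psi=\chi/\|\chi\|$.

As $\|g-1\|\le\theta$, the terms of \eqref{expand} with $|J|>s$ have total norm at
most $\sum_{k>s}(em\theta/k)^k\le2^{-s}$. The other terms move at most $s$
particles, so they increase $\cB$ by at most $4Ms$. Thus
$\|1[\cB>5Ms]\chi\|\le2^{1-s}$, and
$$\langle\cB\rangle\le5Ms+m\,4^{1-s}e^{2\ell}\le\Lambda^{-60}m .$$

On the other hand, $\theta M\le1$. So every mode counted by $O$ contributes a
factor at most $\cos\theta\le e^{-\theta^2/2}$ to the product of cosines. Let
$x=\frac12\Lambda^{-11}m$. Then $\|1[O>x]\chi\|^2\le e^{-\theta^2x}$, and
$\theta^2x\ge\Lambda^{-143}m/288\ge3\ell$. Therefore
$$\langle O\rangle\le x+me^{-\ell}<\Lambda^{-11}m .$$
This contradicts Proposition \ref{uncertain}.
\end{proof}

We can now prove the main result, in a slightly stronger form than announced.

\begin{theorem}\label{main}
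There are absolute constants $C_0,n_0$ with the following property. Let
$n\ge n_0$, $\log n\le L\le n^{1/100}$ and $T\ge\tau L^{C_0}$. Under Assumption
\ref{gap}, the law of $U_T$ is a mixture $(1-\varepsilon)\nu+\varepsilon\nu'$ of
probability measures, with $\varepsilon\le e^{-L}$, such that
$$\Big|\int\Phi\,d\nu-\int\Phi\,d\mu_n\Big|\le e^{-L}\int|\Phi|\,d\mu_n$$
for every polynomial $\Phi$ of degree at most $nL$ in $U,\bar U$. In particular,
$|\E\Phi(U_T)-\int\Phi\,d\mu_n|\le3e^{-L}\sup|\Phi|$.
\end{theorem}

\begin{proof}
Let $\Lambda=L^7$ and $J=\lceil\Lambda^{301}\rceil$. With $C_0=2200$ we have
$T\ge4J\lceil\tau L^5\rceil$. A uniform diagonal unitary has the same law as a
product of independent copies of itself. Hence, in distribution,
$$U_T=R\,D'_{2J}W_{2J}D'_{2J-1}\cdots D'_1W_1D'_0 .$$
Here the $W_k$ are segments of length $2\lceil\tau L^5\rceil$, the $D'_k$ are
uniform diagonal unitaries, $R$ collects the remaining factors, and all these
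matrices are independent.

By Proposition \ref{spread}, all the $W_k$ are $\Lambda$-spread outside an event
of probability $2Je^{-3L}\le e^{-L}$. Let $\nu$ be the law of the product given
that they are all spread. Condition on $R$ and on the $W_k$, and average over the
$D'_k$. Theorem \ref{three}, applied $J$ times, gives
$\|\int\rho_\lambda d\nu\|\le e^{-\Lambda|\lambda|}$ for $0<|\lambda|\le nL$. The
integral vanishes unless $\sum\lambda_i=0$. The representations with zero sum and
$|\lambda|=m$ all occur in one space of dimension $n^m$. So the sum in
\eqref{fourier} is at most $\sum_{m\ge1}n^{2m}e^{-\Lambda m}\le e^{-L}$.
\end{proof}

\section{Local statistics.}\label{sec-local}

\subsection{Arbitrary polynomial models.}

Fix an integer $d$. Let $X(U^1,\dots,U^d)$ be a matrix of size at most $n^d$ whose
entries are polynomials of degree at most $d$ in the entries of the $U^k$ and
their conjugates. The coefficients may depend on $n$ in any way. We assume that
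$X$ is selfadjoint and $\|X\|\le1$ whenever the $U^k$ are unitary. After
normalization, this covers every selfadjoint noncommutative polynomial in the
$U^k$, their adjoints and bounded constant matrices.

Write the eigenvalues of $X$ as $\cos\vartheta_l$ with $\vartheta_l\in[0,\pi]$.
For a Borel set $I$, let $\mathcal N(I)$ be the number of $\vartheta_l$ in $I$.
Let $I^+$ be the neighborhood of $I$ of radius $\delta=1/(n\log n)$.

\begin{theorem}\label{transfer}
Let $U^1,\dots,U^d$ be independent products of the form \eqref{model} that satisfy
Assumption \ref{gap}, with $T\ge\tau(\log n)^{4C_0}$. Fix $r\ge1$ and $A>0$. For
$n\ge n_0(d,r,A)$ and all Borel sets $I_1,\dots,I_r$,
$$\E\prod_{j=1}^r\mathcal N(I_j)\le
\E_{\mathrm{Haar}}\prod_{j=1}^r\mathcal N(I_j^+)+n^{-A}.$$
The same inequality holds with the two expectations exchanged. Both also hold when
$X$ takes unitary values and the $\vartheta_l$ are its eigenangles.
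\end{theorem}

\begin{proof}
Let $a=\lceil20/\delta\rceil$ and $b=\lceil(\log n)^2\rceil$. Consider the
trigonometric polynomial $(\sin(a\vartheta/2)/\sin(\vartheta/2))^{2b}$, of degree
at most $ab$. It is at least $(2a/\pi)^{2b}$ for $|\vartheta|\le\pi/a$, and at
most $(2\pi/\delta)^{2b}$ for $\delta/2\le|\vartheta|\le\pi$. Normalized as a
probability density, it gives mass at most $\eta=a4^{-b}$ to the latter set.

Convolve this density with the indicator of the $\delta/2$-neighborhood of
$I_j\cup(-I_j)$ in the circle. We get a polynomial $h_j$ of degree at most $ab$
such that, for $\vartheta\in[0,\pi]$,
$$0\le h_j(\cos\vartheta)\le1,\qquad
1_{I_j}(\vartheta)-\eta\le h_j(\cos\vartheta)\le1_{I_j^+}(\vartheta)+\eta .$$
The polynomial $\Phi=\prod_j\Tr h_j(X)$ is bounded by $n^{dr}$ and has degree at
most $drab\le n(\log n)^4$. Apply Theorem \ref{main} with $L=(\log n)^4$,
replacing the $U^k$ by Haar matrices one at a time. The two expectations of $\Phi$
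differ by at most $3dn^{dr}e^{-L}$. Comparing $\Phi$ with the products of counts
costs $O(r\eta n^{dr})$. Both errors are smaller than any power of $n$. In the
unitary case, use $I_j$ in place of $I_j\cup(-I_j)$.
\end{proof}

\subsection{Two projections: bulk, soft edge and hard edge.}

Let $\pi,\tilde\pi$ be constant projections of ranks $q\le\tilde q$, with
$q+\tilde q\le n$. Assume that $q/n$ and $\tilde q/n$ have positive limits. Let
$$X(U)=2\pi U\tilde\pi U^*\pi-1,$$
viewed as an operator on the range of $\pi$.

We recall the results of \cite[Theorem 2.2 and Section 4]{Co}. For Haar $U$, the
eigenvalues of $X(U)$ form the $q$-point Jacobi unitary ensemble with weight
$(1-x)^{n-q-\tilde q}(1+x)^{\tilde q-q}$. This process is determinantal. After an
affine change of variable, its kernel converges locally uniformly to:
\begin{itemize}
\item[(a)] the sine kernel, at scale $n^{-1}$, around an interior point of the
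limiting support;
\item[(b)] the Airy kernel, at scale $n^{-2/3}$, at the upper edge, if
$(n-q-\tilde q)/n$ has a positive limit;
\item[(c)] the Bessel kernel of index $\tilde q-q$, at scale $n^{-2}$, at $-1$, if
$\tilde q-q$ is constant.
\end{itemize}

\begin{theorem}\label{jacobi}
Suppose that Assumption \ref{gap} holds and that $T\ge\tau(\log n)^{4C_0}$. In the
cases {\rm(a), (b), (c)}, and with the same changes of variable, the eigenvalues
of $X(U_T)$ converge respectively to the sine, Airy and Bessel point processes.
The eigenangles of $U_T$ around any fixed angle, multiplied by $n/2\pi$, converge
to the sine process. The convergence holds in distribution, and for all joint
moments of the numbers of points in bounded intervals.
\end{theorem}

\begin{proof}
In cases (a) and (b), the rescaled variable is an $O(n)$-Lipschitz function of
$\vartheta$. In case (c) its square root is, because
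$\sqrt{1+\cos\vartheta}=\sqrt2\cos(\vartheta/2)$. So passing from $I$ to $I^+$
enlarges a bounded interval by $o(1)$ in the rescaled variable.

Fix $\varepsilon>0$ and some bounded intervals. By Theorem \ref{transfer}, each
joint moment of their counts lies, up to $o(1)$, between the Haar moments for the
intervals shrunk and enlarged by $\varepsilon$. The Haar moments converge because
the kernels do. Their limits are continuous in $\varepsilon$, as the limiting
kernels are locally bounded. This proves the convergence of moments. The limiting
counts have exponential moments, so convergence in distribution follows. For the
eigenangles, use the classical convergence of the kernel of the circular unitary
ensemble in the same way.
\end{proof}

\section{Concluding remarks.}\label{sec-end}

\subsection{Examples.}

By \eqref{poincare}, estimating $\tau$ only requires lower bounds on the
conductances $w_{ij}$.

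\emph{Schr\"odinger evolution with noise.}
Let $H$ be the adjacency matrix of a connected graph with degrees at most
$\Delta$ and Laplacian spectral gap $\gamma$. Take $V_t=e^{-ihH}$ with
$0<h\le1/(2\Delta^2)$. Then $U_T$ is the propagator of a particle kicked by a
random potential that is renewed at each step. We have
$\|V_t-1+ihH\|\le h^2\Delta^2\le h/2$. So on every edge
$w_{ij}\ge|V_t(i,i)|^2|V_t(i,j)|^2\ge h^2/16$, and we may take
$\tau=16/(h^2\gamma)$. On a torus of side $R$ and fixed dimension, with $h$ fixed,
universality therefore holds after $R^2(\log R)^{C}$ steps.

In the next two examples the law of each $V_t$ is invariant under conjugation by
diagonal unitaries. The phases can then be moved to the left, so that $U_T$ has
the law of $D_0V_T\cdots V_1$. If $\pi$ is a coordinate projection, $D_0$ does not
affect the spectrum of $X(U_T)$. In that case Theorem \ref{jacobi} applies to
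$V_T\cdots V_1$ itself. It describes the entanglement spectrum of a set of sites,
for free fermions started from an arbitrary Slater state $\tilde\pi$.

\emph{Random circuits.}
Let $V_t$ apply a Haar element of $\mathbb U_2$ to a pair $\{i,j\}$ chosen with
probability $p_{ij}$. Then $w_{ij}=p_{ij}/3$, so $\tau$ is three times the inverse
Laplacian gap of the weighted graph $(p_{ij})$. Uniform weights give the unitary
Kac walk, with $\tau$ of order $n$. One may also take for $V_t$ one period of a
brickwork circuit with a bounded number of layers. With probability bounded below,
the gates in the light cone of a given edge are close to the identity, except for
one balanced gate on that edge. Hence $w_{ij}$ is bounded below on every edge, and
$\tau=O(R^2)$ on the torus.

\emph{The quantum symmetric simple exclusion process} \cite{BBJ}.
This is the unitary diffusion driven by the Hamiltonian increments
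$$\sum_{i<j}\sqrt{c_{ij}}\,\big(e_ie_j^*\,dZ^{ij}+e_je_i^*\,d\bar Z^{ij}\big),$$
where the $Z^{ij}$ are independent complex Brownian motions with
$\E|Z^{ij}_t|^2=t$. Let $V_t$ be its increments over steps of length $h$. For
fixed $n$ we have $w_{ij}=2c_{ij}h+o(h)$ as $h\to0$. Taking $h$ small, we see that
our results hold at all times beyond $\gamma^{-1}(\log n)^{4C_0}$, where $\gamma$
is the Laplacian gap of the arbitrary weighted graph $(c_{ij})$.

\subsection{Optimality of the time scale.}

\begin{proposition}\label{lower}
Suppose that $V_t=V$ is constant and that $K=(|V_{ai}|^2)$ is symmetric. Let
$\tau$ be the best constant in Assumption \ref{gap}. Then there is a quadratic
polynomial $\Phi$ with $|\Phi|\le1$ and $\int\Phi\,d\mu_n=0$, such that
$|\E\Phi(U_T)|=(1-\tau^{-1})^{T/2}$.
\end{proposition}

\begin{proof}
There is a real unit eigenvector $g$ of $K$, with zero sum, whose eigenvalue has
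modulus $(1-\tau^{-1})^{1/2}$. Let $G=\mathrm{diag}(g)$ and
$\Phi(U)=\Tr(GUGU^*)$. Averaging $D_tYD_t^*$ keeps the diagonal of $Y$. So
$\E\Phi(U_T)$ is the $T$-th power of that eigenvalue.
\end{proof}

This covers the Schr\"odinger evolution above. There, the time in Theorem
\ref{main} is sharp up to the power of $L$.

\subsection{Open problems.}

We have not tried to optimize $C_0$, and the value we obtain is surely far from
the truth. The proof uses continuous phases, through the Lie algebra identity
\eqref{mean}. It does not treat orthogonal matrices separated by random signs. It
also needs the phases to be renewed. When the same diagonal matrix is repeated at
every step, as in the conjecture of \cite{Ta}, Anderson localization can occur,
and Assumption \ref{gap} alone cannot suffice.

\end{document}
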